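\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\on}{\operatorname}
\newcommand{\Gal}{\on{Gal}}
\newcommand{\Aut}{\on{Aut}}
\newcommand{\Spec}{\on{Spec}}
\newcommand{\Bun}{\on{Bun}}
\newcommand{\Lie}{\on{Lie}}
\newcommand{\GL}{\on{GL}}
\newcommand{\ad}{\on{ad}}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbG}{\mathbb G}
\newcommand{\calO}{\mathcal O}
\newcommand{\calG}{\mathcal G}
\newcommand{\calT}{\mathcal T}
\newcommand{\calP}{\mathcal P}
\newcommand{\calV}{\mathcal V}
\newcommand{\scrA}{\mathscr A}
\newcommand{\longto}{\longrightarrow}

\begin{document}

\title[Torsors over $p$-adic curves]{On the finiteness of unramified torsors\\ over $p$-adic curves}
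\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{section}{1}

Let $k$ be a local field of characteristic $0$, and let $U$ be a smooth connected curve over $k$ with function field $F$. We prove that the torsors under a smooth affine $U$-group scheme fall into finitely many isomorphism classes over $F$ (Theorem \ref{main}). Nothing is assumed about the type of the group, the reduction of the curve, or the residue characteristic of $k$. It follows that a semisimple $F$-group has only finitely many forms with good reduction on $U$, and that the global-to-local map in Galois cohomology has finite fibers for every linear algebraic $F$-group. These two statements are the Finiteness Conjecture for groups with good reduction and the Properness Conjecture of A. and I. Rapinchuk \cite{RR}, \cite{Ra2}, for curves over local fields. The second one also answers, over $p$-adic fields, the question of Harbater, Hartmann and Krashen \cite[\S 1]{HHK} whether the obstruction to the local-global principle is finite for groups which are not rational.

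The earlier results for $p$-adic curves that we know of treat particular classes of groups. Harari and Szamuely \cite{HS} deal with tori. Spinor groups, certain unitary groups and groups of type $G_2$ are handled by means of unramified cohomology in \cite{CRR}, \cite{Ra1}, and such methods reach some groups over $p$-adic surfaces \cite{Ra2}. Quasi-split simply connected groups, rational groups and groups defined over the ring of integers are studied by patching in \cite{CPS}, \cite{HHK}, \cite{CHHKPS}. Our proof uses no cohomological invariants and no classification.

One step of our proof resembles the method of Richarz \cite[\S\S 1.1, 1.2]{Ri}, who lets the Galois group act on the Iwahori-Weyl group and the apartment over an extension field, and descends by taking fixed points. We twist this action by the cocycle of a torsor, so that a fixed point gives an integral model of the torsor. This is applied twice. At the points at infinity of $U$, it puts all torsors on a single orbifold curve. At a Gauss valuation over an ultrapower of $k$, it shows that a sequence of torsors has a limit. The second valuation has residue characteristic $0$, which is why no prime has to be excluded. The plan of combining an openness statement with compactness is taken from Koll\'ar's work on $R$-equivalence \cite{Ko}. For schematic curves, versions of our openness statement (Proposition \ref{rigid}) are due to Gille, Parimala and Suresh \cite{GPS} and to Bruneaux and Scavia \cite{BrS}. We prove the orbifold version that we need.

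\medskip

Until \S 1.4, the field $k$ is any field of characteristic $0$. Let $X$ be a smooth projective geometrically connected curve over $k$, and let $F=k(X)$. For a closed point $x\in X$, denote by $F_x$ the completion of $F$ at $x$. Let $G$ be a connected reductive $F$-group. Let $H$ be the split reductive $\bbQ$-group with the same root datum, with split maximal torus $T$ and Weyl group $W_0$. All torsors are taken for the \'etale topology.

\subsection{Fixed points in the apartment}
Let $L$ be a field, and let $A\subset L$ be a subring containing $\bbQ$. Denote by $\bar A$ the integral closure of $A$ in an algebraic closure $\bar L$, and put $\Sigma=\Gal(\bar L/L)$. Let $N$ be either the normalizer $N_H(T)$ or the group $\Aut(H,T)$ of automorphisms of $H$ which preserve $T$. In both cases the identity component $N^0$ is a split torus, and every component of $N$ has a $\bbQ$-point.

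\begin{dfn}\label{IW}
i) The \emph{Iwahori-Weyl group} of $N$ over $\bar A$ is $W=N(\bar L)/N^0(\bar A)$. \smallskip\\
ii) The \emph{apartment} is the $W$-set $\scrA=N(\bar L)/N(\bar A)$. Its base point is denoted by $o$.
\end{dfn}

The group $\bar L^\times/\bar A^\times$ is divisible. It is torsion free because $\bar A$ is integrally closed in $\bar L$. Hence
\[
\scrA=N^0(\bar L)/N^0(\bar A)=X_*(N^0)\otimes(\bar L^\times/\bar A^\times)
\]
is a $\bbQ$-vector space, on which $W$ acts by affine maps. Suppose that $A$ is a complete discrete valuation ring and $N=N_H(T)$. Then $W$ is the union of the Iwahori-Weyl groups \cite[Definition 1.1]{Ri} of $H$ over the finite extensions of $L$, and $\scrA=X_*(T)\otimes\bbQ$ is the set of rational points of the usual apartment.

We allow the action of $\Sigma$ on $N(\bar L)$ to be twisted by a continuous cocycle of automorphisms of $N$ defined over $\bar A$. In any case $\Sigma$ acts linearly on $\scrA$. A cocycle $z\colon\Sigma\to N(\bar L)$ defines a second action
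\begin{equation}\label{star}
\sigma\star b=z_\sigma\cdot\sigma(b),\qquad \sigma\in\Sigma,\ b\in\scrA.
\end{equation}

\begin{lem}\label{fix}
The action \eqref{star} has a fixed point. If $t\cdot o$ is a fixed point, where $t\in N^0(\bar L)$, then the cocycle $\sigma\mapsto t^{-1}z_\sigma\sigma(t)$ takes values in $N(\bar A)$.
\end{lem}

\begin{proof}
The action is affine, and its orbits are finite by continuity. So the barycenter of the orbit of $o$ is fixed. If $t\cdot o$ is fixed, then $t^{-1}z_\sigma\sigma(t)$ lies in the stabilizer of $o$, which is $N(\bar A)$.
\end{proof}

For $A=k$ this is a form of the reduction of torsors to finite subgroups, due to Chernousov, Gille and Reichstein \cite{CGR}. We use this case first. The group $G$ has a maximal $F$-torus, so it is the twist of $H$ by a cocycle with values in $\Aut(H,T)(\bar F)$. By Lemma \ref{fix}, we may take the values in $\Aut(H,T)(\bar k)$. Thus there is a finite Galois extension $F_1/F$, with field of constants $k_1$, such that $G$ is the twist of $H$ by a cocycle
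\begin{equation}\label{cocycle}
a\colon\Gal(F_1/F)\longto\Aut(H,T)(k_1).
\end{equation}
We fix $F_1$ and $a$. From now on $N=N_H(T)$, and all Galois actions on $H$ and $N$ are twisted by $a$. If $L$ is an extension of $F$, then every class in $H^1(L,G)$ is represented by a cocycle with values in $N(\bar L)$, because the corresponding twist of $G_L$ has a maximal $L$-torus.

\begin{lem}\label{divisible}
Let $A$ be a valuation ring which contains $F$ and has divisible value group. Then every $G$-torsor over the fraction field $L$ of $A$ extends to a $G$-torsor over $A$.
\end{lem}

\begin{proof}
By Lemma \ref{fix}, the torsor is given by a cocycle $\Gal(L'/L)\to N(A')$, where $L'/L$ is a finite Galois extension containing $F_1$, and $A'$ is the integral closure of $A$ in $L'$. By Galois descent, it is enough to show that $A'$ is finite \'etale over $A$.

The strict henselization $A^{\rm sh}$ is a henselian valuation ring with divisible value group, whose residue field is algebraically closed of characteristic $0$. By Ostrowski's theorem its fraction field is algebraically closed, cf. \cite{EP}. Integral closure commutes with ind-\'etale base change. Hence $A'\otimes_AA^{\rm sh}$ is a finite product of copies of $A^{\rm sh}$, and the claim follows by faithfully flat descent.
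\end{proof}

For a discrete valuation we need to bound the denominator of the fixed point. Put
\[
d=[F_1:F]\cdot|W_0|,\qquad n=(d!)^2.
\]

\begin{lem}\label{discrete}
Let $L=F_x$, and let $L'/L$ be a finite Galois extension which contains $F_1$ and has ramification index divisible by $n$. Then for every $G$-torsor $Z$ over $L$, the $H$-torsor $Z_{L'}$, together with its action of $\Gal(L'/L)$, extends over the valuation ring $\calO_{L'}$.
\end{lem}

\begin{proof}
Represent $Z$ by a cocycle $z\colon\Sigma\to N(\bar L)$. On $\Gal(\bar L/LF_1)$ it induces a homomorphism to $W_0$. Let $L_2$ be the fixed field of the kernel. This kernel consists of the elements which fix $LF_1$ and act trivially on the set $W_0$ under $w\mapsto z_\sigma\sigma(w)$. So $L_2/L$ is Galois, of degree at most $d$. On $\Gal(\bar L/L_2)$ the cocycle has values in the split torus $T$. By Hilbert's Theorem 90, we may assume that $z$ is a cocycle $\Gal(L_2/L)\to N(L_2)$.

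Take $A=\calO_L$ and identify $\scrA$ with $X_*(T)\otimes\bbQ$, where a uniformizer of $L$ has valuation $1$. The action \eqref{star} now goes through the Iwahori-Weyl group over $L_2$. Hence the orbit of $o$ lies in $\frac1e X_*(T)$, where $e$ is the ramification index of $L_2/L$. Both $e$ and the cardinality of the orbit divide $d!$. So the barycenter lies in $\frac1nX_*(T)$, and it is of the form $t\cdot o$ with $t\in T(L')$.

Put $L_3=L_2L'$. By Lemma \ref{fix}, the torsor $Z$ is represented by a cocycle $\Gal(L_3/L)\to N(\calO_{L_3})$. This gives an equivariant $H$-torsor over $\calO_{L_3}$. The extension $L_3/L'$ is unramified by Abhyankar's lemma, since $e$ divides $n$ and the residue characteristic is $0$. Therefore the torsor descends to a $\Gal(L'/L)$-equivariant torsor over $\calO_{L'}$.
\end{proof}

\subsection{Passage to a covering of $X$}
Let $U\subset X$ be a non-empty open subset over which the normalization of $X$ in $F_1$ is \'etale. Twisting $H$ by \eqref{cocycle} gives a reductive group scheme $\calG$ over $U$ with generic fiber $G$. Choose a function $f\in F^\times$ with a simple zero at every point of $X\setminus U$, and put
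\[
F'=F_1(\mu_n,f^{1/n}),\qquad \Gamma=\Gal(F'/F).
\]
Let $Y$ be the normalization of $X$ in $F'$. We view $Y$ as a smooth projective curve over $k$. It is connected, but need not be geometrically connected. The group $\Gamma$ acts on $Y$, and through $a$ on the group scheme $H\times Y$.

\begin{dfn}
i) Let $R$ be a $k$-algebra. An \emph{equivariant torsor} on $Y_R$ is an $H$-torsor on $Y_R$ with an action of $\Gamma$ which is compatible with the actions on $Y_R$ and on $H\times Y_R$. \smallskip\\
ii) Let $K/k$ be a field extension such that $k$ is algebraically closed in $K$. The generic fiber of an equivariant torsor $E$ on $Y_K$ descends to a $G$-torsor over $K(X)$. Its class $[E]\in H^1(K(X),G)$ is the \emph{generic class} of $E$.
\end{dfn}

Equivariant torsors are a familiar substitute for torsors under parahoric group schemes, cf. \cite{BaS}. The point of the next proposition is that one covering serves for all torsors.

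\begin{prop}\label{cover}
Every class in the image of $H^1(U,\calG)\to H^1(F,G)$ is the generic class of an equivariant torsor on $Y$.
\end{prop}

\begin{proof}
A $\calG$-torsor on $U$ pulls back to an equivariant torsor on the preimage of $U$. Let $x\in X\setminus U$, and let $y\in Y$ lie over $x$. The ramification index at $y$ is divisible by $n$. By Lemma \ref{discrete}, the torsor extends over the completed local ring at $y$, equivariantly for the stabilizer of $y$. Transport this extension by $\Gamma$ to the other points over $x$, and glue by the theorem of Beauville and Laszlo.
\end{proof}

We use the following standard fact. If $Q$ is a $k$-scheme of finite type and $Z\to Y\times Q$ is affine of finite type, then the functor of sections of $Z$ is represented by a scheme which is affine of finite type over $Q$. This applies to isomorphisms of $H$-torsors, and hence to equivariant structures on a given $H$-torsor. Fix an embedding $H\subset\GL_r$. Since $\GL_r/H$ is affine, it also applies to reductions of a vector bundle to $H$.

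Let $\Bun$ be the $k$-stack of equivariant torsors. The stack of all $H$-torsors on $Y$ is algebraic and locally of finite type, cf. \cite[Proposition 1]{He}. By the above, so is $\Bun$, and its diagonal is affine. Taking $\Gamma$-invariants is exact on $k$-vector spaces. So obstructions to deforming $E$ lie in $H^2(Y,\ad E)^\Gamma=0$. Thus $\Bun$ is smooth, and its tangent space at $E$ is $H^1(Y,\ad E)^\Gamma$.

We call a class in $H^1(F,G)$ \emph{irreducible} if the corresponding twist of $G$ has no proper parabolic $F$-subgroup.

\begin{prop}\label{bounded}
There are an affine $k$-scheme $S$ of finite type and an equivariant torsor on $Y\times S$, with fibers $E_s$, such that the following holds. If $E$ is an equivariant torsor on $Y$ and $[E]$ is irreducible, then $[E]=[E_s]$ for some $s\in S(k)$.
\end{prop}

\begin{proof}
On each component of $Y_{\bar k}$, the group scheme $\Aut(E)$ has a canonical parabolic subgroup, which is the whole group if and only if $E$ is semistable there \cite{Be}. Being canonical, these subgroups are permuted by $\Gal(\bar k/k)$ and by $\Gamma$. They descend to a parabolic $F$-subgroup of the twist of $G$ by $[E]$. Hence $E$ is semistable.

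Let $\delta(E)\in\on{Hom}(X^*(H),\bbZ)$ be the map which sends a character $\chi$ to the degree of the line bundle $\chi(E)$. It is $\Gamma$-invariant. Let $\mathcal L$ be the pullback to $Y$ of a line bundle of positive degree on $X$, and let $\nu$ be a $\Gamma$-invariant central cocharacter of $H$. Twisting $E$ by $\nu(\mathcal L)$ does not change $[E]$, and it adds $\deg(\mathcal L)\langle\,\cdot\,,\nu\rangle$ to $\delta(E)$. These elements form a subgroup of finite index in $\on{Hom}(X^*(H),\bbZ)^\Gamma$. So we may assume that $\delta(E)$ belongs to a fixed finite set.

By Ramanathan \cite{Ram}, the semistable $H$-torsors of a given degree on a smooth projective curve in characteristic $0$ form a bounded family. Hence the rank $r$ vector bundles $\calV$ attached to our torsors have only finitely many degrees, and there is an $m$ such that all $\calV(m)$ are globally generated with $H^1(Y,\calV(m))=0$. The choice of a $k$-basis of $H^0(Y,\calV(m))$ makes $\calV$ a $k$-point of one of finitely many Quot schemes. Let $Q$ be the union of their open subschemes on which the quotient is locally free of rank $r$. Let $S\to Q$ be the scheme of finite type which parametrizes a reduction to $H$ together with an equivariant structure. Finally, replace $S$ by the disjoint union of the members of a finite affine open covering.
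\end{proof}

\subsection{Passage to a valuation ring}
In this section, $O$ is a henselian valuation ring which contains $k$, has residue field $k$, and has divisible value group. Its rank is arbitrary. Let $K$ be its fraction field. Note that $k$ is algebraically closed in $K$.

Let $\eta$ be the generic point of the closed fiber of $Y_O$, and let $O_\eta$ be the local ring at $\eta$. Let $\Spec B\subset Y$ be a non-empty affine open subset, and let $(b_i)$ be a $k$-basis of $B$. Since $B$ is a domain, the Gauss formula $v(\sum b_i\otimes c_i)=\min v(c_i)$ defines a valuation on $B\otimes K$. Its valuation ring in $K(Y)$ is $O_\eta$. Thus $O_\eta$ has the same value group as $O$, and
\begin{equation}\label{hartogs}
B\otimes O=(B\otimes K)\cap O_\eta.
\end{equation}
The same remarks apply to $X$.

The next lemma is an instance of purity for torsors on relative curves, cf. \cite[\S 6]{CS} for the noetherian case and \cite{GL} for valuation rings. We include a short proof.

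\begin{lem}\label{purity}
Restriction is an equivalence from the groupoid of $H$-torsors on $Y_O$ to the groupoid of triples consisting of an $H$-torsor on $Y_K$, an $H$-torsor on $\Spec O_\eta$, and an isomorphism between them over $K(Y)$.
\end{lem}

\begin{proof}
By \eqref{hartogs}, a section over $Y_K$ of an affine $Y_O$-scheme extends to $Y_O$ as soon as it is regular at $\eta$. Applied to schemes of isomorphisms, this gives full faithfulness. Applied to schemes of reductions from $\GL_r$ to $H$, it reduces essential surjectivity to the case $H=\GL_r$.

So let $\calV_K$ be a vector bundle on $Y_K$, and let $\Lambda$ be a free $O_\eta$-lattice in its generic fiber. A basis of $\Lambda$ defines an injection $\calV_K\to K(Y)^r$. Fix an effective ample divisor $D$ on $Y$. For $m$ large, there is a non-zero $h\in H^0(Y_K,\calO(mD))$ such that $h\calV_K\subset\calO(mD)^r$. After multiplying $h$ by an element of $K^\times$, we may assume that it is a unit of $O_\eta$. We obtain an injection $\calV_K\to\calO(mD)^r$ with cokernel of finite length, which identifies $\Lambda$ with $O_\eta^r$.

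The Quot scheme of quotients of $\calO(mD)^r$ of this length is proper. Hence the cokernel extends to a quotient on $Y_O$ which is flat and finitely presented, and whose support is finite over $O$. The kernel $\calV$ of the quotient map is flat over $O$. Its fibers are subsheaves of vector bundles on smooth curves, so $\calV$ is a vector bundle. Its stalk at $\eta$ is $O_\eta^r=\Lambda$.
\end{proof}

\begin{prop}\label{extend}
Every equivariant torsor on $Y_K$ extends to an equivariant torsor on $Y_O$.
\end{prop}

\begin{proof}
Let $A$ be the local ring of $X_O$ at the generic point of its closed fiber. It is a valuation ring which contains $F$ and has divisible value group, and $O_\eta$ is a Galois covering of $A$ with group $\Gamma$. By Lemma \ref{divisible}, the generic class extends to a $G$-torsor over $A$. Its pullback to $O_\eta$ is equivariant. Now apply Lemma \ref{purity}. The action of $\Gamma$ extends by full faithfulness.
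\end{proof}

\begin{prop}\label{rigid}
Let $E$ be an equivariant torsor on $Y_O$ with closed fiber $E_0$. Then $E_K$ and $E_0\otimes_kK$ have the same generic class in $H^1(K(X),G)$.
\end{prop}

\begin{proof}
We construct a family of modifications of $E_0$ which is smooth over $\Bun$. Let $U_0\subset X$ be the open subset over which $Y$ is \'etale. Over $U_0$, the group scheme $\Aut(E_0)$ descends to a reductive group scheme $\calG_0$, and equivariant torsors are the same as $\calG_0$-torsors. Under this identification $E_0$ is the trivial torsor.

Consider the following data: a non-empty open subset $U_1\subset U_0$, a maximal torus $\calT$ of $\calG_0|_{U_1}$, a connected finite \'etale covering $\pi\colon V\to U_1$ which splits $\calT$, a cocharacter $\lambda$ of $\calT_V$, and a closed point $y\in V$. Let $S_y$ be the Hilbert scheme of effective divisors on $V$ of degree $[k(y):k]$. It is smooth, and the divisor $y$ is a $k$-point of it. Let $D\subset V\times S_y$ be the universal divisor, and put
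\[
Z_y=\pi(D)\cup(\pi(y)\times S_y).
\]
This set is finite over $S_y$, and so it is closed in $X\times S_y$. The line bundle $\calO(D-y\times S_y)$ is a torsor under $\on{Res}_{V/U_1}\bbG_m$ on $U_1\times S_y$, and it is trivialized outside $Z_y$. Push it out along
\[
\on{Res}_{V/U_1}\bbG_m\overset{\lambda}{\longto}\on{Res}_{V/U_1}\calT_V\xrightarrow{\ \rm norm\ }\calT\subset\calG_0,
\]
and glue the result with $E_0$ outside $Z_y$. This defines a morphism $S_y\to\Bun$ which sends the point $y$ to $E_0$.

We compute its differential. The tangent space of $S_y$ at $y$ is the space $\calO_V(y)|_y$ of polar parts $\varphi$ of order at most $1$ at $y$. The corresponding first order deformation of the line bundle has transition function $1\pm\varepsilon\varphi$. Hence the image of $\varphi$ in $H^1(Y,\ad E_0)^\Gamma$ is, up to sign, the class of the polar part $\on{Tr}_\pi(\varphi\cdot d\lambda)$ at $\pi(y)$. By Serre duality, a linear form on $H^1(Y,\ad E_0)^\Gamma$ is an element
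\[
\omega\in H^0(Y,(\ad E_0)^\vee\otimes\Omega_Y)^\Gamma.
\]
Over $U_0$ it descends to a section of $\Lie(\calG_0)^\vee\otimes\Omega_X$. Its value on the image of $\varphi$ is
\begin{equation}\label{residue}
\pm|\Gamma|\cdot\on{Tr}_{k(y)/k}\on{res}_y\bigl(\varphi\cdot\langle\pi^*\omega,d\lambda\rangle\bigr).
\end{equation}
If the differential form $\langle\pi^*\omega,d\lambda\rangle$ on $V$ does not vanish at $y$, then \eqref{residue} is non-zero for some $\varphi$.

Assume that $\omega\neq0$. The regular semisimple elements are Zariski dense in the Lie algebra of $\calG_{0,F}$, so this Lie algebra is spanned by the Lie algebras of the maximal $F$-tori. We may therefore choose $U_1$, $\calT$, $V$ and $\lambda$ such that $\langle\pi^*\omega,d\lambda\rangle\neq0$. This form vanishes at only finitely many points $y$. Since $H^1(Y,\ad E_0)^\Gamma$ has finite dimension, we find by induction finitely many data, with points $y_1,\ldots,y_m$ having distinct images in $X$, such that the images of the differentials span $H^1(Y,\ad E_0)^\Gamma$.

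Let $S'\subset\prod_iS_{y_i}$ be the open subset over which the $Z_{y_i}$ are disjoint. It contains the point $s_0=(y_i)_i$. Performing all the modifications at once gives a morphism $S'\to\Bun$, whose differential at $s_0$ is surjective. Source and target are smooth, so the morphism is smooth at $s_0$.

The torsor $E$ is an $O$-point of $\Bun$. The scheme $S'\times_{\Bun}\Spec O$ has a $k$-point over $s_0$, at which it is smooth over $O$. As $O$ is henselian, this point lifts to a section. Thus $E$ is the member of our family at some point of $S'(O)$. By construction, $E$ is isomorphic to $E_0\otimes_kO$ outside the preimage of a closed subset of $X_O$ which is finite over $O$. This subset does not contain the generic point of $X_K$.
\end{proof}

\begin{cor}\label{constant}
For every equivariant torsor $E$ on $Y_K$, there is an equivariant torsor $E_0$ on $Y$ such that $[E]=[E_0\otimes_kK]$. \hfill$\Box$
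\end{cor}

\subsection{The finiteness theorem}
From now on $k$ is a local field of characteristic $0$. Fix a non-principal ultrafilter on $\mathbb N$. The words \emph{almost all} refer to this ultrafilter. Let $K$ be the corresponding ultrapower of $k$, and let $O\subset K$ be the subring of classes of bounded sequences.

\begin{lem}\label{ultra}
The ring $O$ is a henselian valuation ring of $K$. It contains $k$, its residue field is $k$, and its value group is divisible.
\end{lem}

\begin{proof}
For $c=(c_i)\in K^\times$, either $|c_i|\leq1$ for almost all $i$, or $|c_i^{-1}|\leq 1$ for almost all $i$. So $O$ is a valuation ring. Since $k$ is locally compact, a bounded sequence has a limit along the ultrafilter. This limit identifies the residue field with $k$. A simple root of a polynomial over $k$ persists under a small change of the coefficients, and it varies continuously. Hence $O$ is henselian.

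Let $m\geq1$. The group $k^\times/(k^\times)^m$ is finite. So we can write $c_i=u_ib_i^m$, with $u_i$ in a fixed finite subset of $k^\times$. Then $(u_i)$ is a unit of $O$, and the valuation of $c$ is divisible by $m$.
\end{proof}

\begin{prop}\label{family}
Let $S$ be an affine $k$-scheme of finite type, and let $E$ be an equivariant torsor on $Y\times S$. Then the set $\{[E_s]\mid s\in S(k)\}\subset H^1(F,G)$ is finite.
\end{prop}

\begin{proof}
Suppose that $(s_i)_{i\in\mathbb N}$ is a sequence in $S(k)$ such that the classes $[E_{s_i}]$ are pairwise distinct. It defines a point $s\in S(K)$. By Lemma \ref{ultra} and Corollary \ref{constant}, there is an equivariant torsor $E_0$ on $Y$ with $[E_s]=[E_0\otimes_kK]$.

Let $\Spec B\subset U$ be a non-empty affine open subset over which $Y$ is \'etale. Over it, we regard $E$ and $E_0$ as torsors under $\calG$. The torsors $E_s$ and $E_0$ become isomorphic over the fraction field of $B\otimes K$. Hence they become isomorphic over $(B\otimes R)[1/h]$, where $R\subset K$ is a finitely generated $k$-subalgebra containing the image of $k[S]$, and $0\neq h\in B\otimes R$. After enlarging $R$, we may assume that one of the coefficients of $h$ in a $k$-basis of $B$ is a unit of $R$.

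The $k$-algebra $R$ is finitely presented. So the inclusion $R\subset K$ is represented by homomorphisms $\rho_i\colon R\to k$, defined for almost all $i$. For almost all $i$, the composite $k[S]\to R\to k$ is the point $s_i$. The image of $h$ in $B$ under $\rho_i$ is non-zero. Specializing the isomorphism along $\rho_i$ gives $[E_{s_i}]=[E_0]$ for almost all $i$, which is a contradiction.
\end{proof}

In the remaining statements, $U$ is any non-empty open subset of $X$, and the groups need not be connected or reductive. Every smooth connected curve over $k$ is such a $U$, once $k$ is replaced by the field of constants.

\begin{thm}\label{main}
Let $k$ be a local field of characteristic $0$. Let $\calG$ be a smooth affine group scheme over $U$ with generic fiber $G$. Then the map
\[
H^1(U,\calG)\longto H^1(F,G)
\]
has finite image.
\end{thm}

\begin{proof}
Shrinking $U$ can only enlarge the image, and we do so freely. We use twisting in the form of \cite[Chap. I, \S 5]{Se}.

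We first reduce to connected reductive groups. Unipotent groups in characteristic $0$ have trivial $H^1$. By twisting, $H^1(F,G)\to H^1(F,G/R_u(G))$ is injective. So we may assume that $\calG$ is an extension of a finite \'etale group scheme $\mathcal F$ by a reductive group scheme $\calG^0$. The group $\pi_1(U)$ is topologically finitely generated, because $\pi_1(U_{\bar k})$ and $\Gal(\bar k/k)$ are. Hence $H^1(U,\mathcal F)$ is finite. After twisting by one of its elements, a non-empty fiber of $H^1(U,\calG)\to H^1(U,\mathcal F)$ is the image of $H^1(U,\calG^0)$. We may therefore assume that $\calG$ is reductive with connected fibers. We proceed by induction on $\dim G$, the case $\dim G=0$ being trivial.

Next we treat the classes which are not irreducible. There are finitely many types of parabolic subgroups. Fix a proper type, and consider the $\calG$-torsors $E$ such that the twist of $G$ by $E$ has a parabolic $F$-subgroup of this type. If there is such a torsor, we twist by it, and so assume that $G$ has a parabolic subgroup $P$ of this type. The scheme of parabolic subgroups of $\calG$ is projective over the curve $U$. So $P$ extends to a parabolic subgroup scheme $\calP\subset\calG$. For each $E$ under consideration, the projective $U$-scheme $E/\calP$ has an $F$-point, and hence a section. Thus $E$ comes from $H^1(U,\calP)$. The map $H^1(F,P)\to H^1(F,P/R_u(P))$ is injective, and the induction hypothesis applies to the reductive quotient of $\calP$. Hence these torsors give finitely many classes over $F$.

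It remains to treat the irreducible classes. After shrinking $U$, the group scheme $\calG$ is the twist of $H$ by \eqref{cocycle}, as in \S 1.2. By Proposition \ref{cover}, every class in the image is the generic class of an equivariant torsor on $Y$. By Proposition \ref{bounded}, the irreducible ones occur at $k$-points of a single family of finite type. By Proposition \ref{family}, there are only finitely many of them.
\end{proof}

A semisimple $F$-group has \emph{good reduction} at $x$ if its base change to $F_x$ is the generic fiber of a semisimple group scheme over the valuation ring of $F_x$.

\begin{cor}\label{good}
Let $G$ be a semisimple $F$-group. Up to $F$-isomorphism, there are only finitely many $F$-forms of $G$ which have good reduction at all closed points of $U$.
\end{cor}

\begin{proof}
Such a form extends to a semisimple group scheme over a dense open subset of $U$. By gluing in the given models at the finitely many remaining points, it extends over $U$. Its class therefore lies in the image of $H^1(U,\Aut(H))\to H^1(F,\Aut(H))$, where $H$ is the split form of $G$. The group $\Aut(H)$ is smooth and affine, so Theorem \ref{main} applies.
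\end{proof}

\begin{cor}\label{proper}
Let $G$ be a linear algebraic group over $F$. Then the map
\[
H^1(F,G)\longto\prod_{x\in U}H^1(F_x,G),
\]
where $x$ runs over the closed points of $U$, has finite fibers.
\end{cor}

\begin{proof}
By twisting, it is enough to show that the kernel is finite for every $G$. After shrinking $U$, the group $G$ extends to a smooth affine group scheme $\calG$ over $U$. A torsor in the kernel extends to a $\calG$-torsor over a dense open subset. At each of the remaining points it is trivial over $F_x$, and we glue in the trivial torsor. So the kernel lies in the image of $H^1(U,\calG)$.
\end{proof}

\begin{rmk}
i) Let $k$ be $p$-adic. The Tate-Shafarevich set of $G$ with respect to all discrete valuations of $F$ is contained in the kernel of the map in Corollary \ref{proper}. By \cite[\S 8]{HHK}, it contains the obstruction sets defined by patching. All these sets are therefore finite. They need not be trivial, even for tori \cite{CPS2}. \smallskip\\
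ii) The set $H^1(U,\calG)$ itself is infinite in general, as one sees for $\calG=\bbG_m$ and $U=X$. \smallskip\\
iii) The conjectures in \cite{RR}, \cite{Ra2} are also made for other base fields satisfying Serre's condition (F), in higher dimension, and for finitely generated fields. We do not prove these cases. The results of \S\S 1.1--1.3 hold for every field $k$ of characteristic $0$, but Lemma \ref{ultra} needs $k$ to be locally compact. The proof gives no explicit bound for the number of classes.
\end{rmk}

\end{document}
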